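\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\tV}{\widetilde{V}}
\newcommand{\tm}{\widetilde{m}}
\newcommand{\trho}{\widetilde{\rho}}
\DeclareMathOperator{\imm}{Imm}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\crs}{cr}

\theoremstyle{plain}
\newtheorem*{Thm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
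\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{example}{Example}
\newtheorem{question}[thm]{Question}

\title{Temperley-Lieb Immanants and the $*$-Operation on Skew Shapes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the conjecture of Bergeron, Biagioli and Rosas that the $*$-operation increases the product of any two skew Schur functions in the Schur positivity order. We deduce it from an extension of the Rhoades-Skandera formula for complementary minors. To every \emph{pair} of colorings of a Jacobi-Trudi matrix we attach a product of two skew Schur functions, and we show that it dominates the sum of the Temperley-Lieb immanants compatible with both colorings. The proof also expresses each Schur coefficient of each of these immanants as the number of points in a transverse intersection.
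\end{abstract}

\tableofcontents

\section{Introduction}

Skew Schur functions are minors of a matrix of complete symmetric functions. For partitions $\lambda,\alpha$ with at most $r$ parts, the Jacobi-Trudi identity reads
\[ s_{\lambda/\alpha}=\det\big(h_{\lambda_i-\alpha_j-i+j}\big)_{i,j=1}^r, \]
and this is zero unless $\alpha\subseteq\lambda$. We write $\langle f,s_\nu\rangle$ for the coefficient of $s_\nu$ in a symmetric function $f$, and $f\ge_s g$ if every Schur coefficient of $f-g$ is nonnegative.

This paper connects two constructions involving products of two skew Schur functions.

The first is the family of Temperley-Lieb immanants of Rhoades and Skandera \cite{RS}. These are indexed by non-crossing matchings. A product of two complementary minors is recorded by a coloring of the rows and columns, and it equals the sum of the immanants whose matchings are compatible with that coloring. On Jacobi-Trudi matrices the immanants are Schur positive \cite{RS2}, and Nguyen and Pylyavskyy \cite{NP} gave a tableau rule for their coefficients.

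The second is an operation that Fomin, Fulton, Li and Poon \cite{FFLP} found while comparing eigenvalues with singular values.

\begin{definition}[The $*$-operation]
For partitions $\lambda,\mu$ written with $r$ parts each, zeros allowed, define $(\lambda,\mu)^*=(\lambda^*,\mu^*)$ by
\[ \lambda^*_i=\lambda_i-i+\#\{j:\mu_j-j\ge\lambda_i-i\},\qquad
\mu^*_j=\mu_j-j+1+\#\{i:\lambda_i-i>\mu_j-j\}. \]
Following Bergeron, Biagioli and Rosas \cite{BBR}, a pair of skew shapes $(\lambda/\alpha,\mu/\beta)$ is sent to $(\lambda^*/\alpha^*,\mu^*/\beta^*)$, where $(\alpha^*,\beta^*)=(\alpha,\beta)^*$.
\end{definition}

\begin{question}
Is $s_{\lambda^*/\alpha^*}\,s_{\mu^*/\beta^*}\ge_s s_{\lambda/\alpha}\,s_{\mu/\beta}$ for all skew shapes $\lambda/\alpha$ and $\mu/\beta$?
\end{question}

Bergeron, Biagioli and Rosas conjectured in 2004 that the answer is yes \cite[Conjecture 2.9]{BBR}, and remarked that no geometric meaning for the inequality was known. The case $\alpha=\beta=\emptyset$ is \cite[Conjecture 5.1]{FFLP}. The skew cases proved in \cite[Theorem 3.1]{BBR} are those in which all four partitions are hooks, and those in which $\lambda=\emptyset$ and $\mu/\beta$ has no $2\times2$ square. We know of no earlier proof for general skew shapes.

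Several neighboring inequalities are theorems. Lam, Postnikov and Pylyavskyy \cite{LPP} used Temperley-Lieb immanants to prove the cell transfer inequality and a different conjecture from \cite{FFLP}; see \cite{CCPS} for recent work along these lines. Speyer \cite{Spe} proved the Lam-Postnikov-Pylyavskyy conjecture, which compares products $s_\lambda s_\mu$ with $\lambda+\mu$ fixed. These results do not apply directly here. The $*$-operation changes $\lambda+\mu$, and it also changes the multiset of rows of the Jacobi-Trudi matrix.

Lu, Ren, Shen and Wang \cite{LRSW} treat the Rhoades-Skandera formula as a linear system which determines the immanants, and they work with that system by exchanging the colors at the two ends of a strand. We make similar exchanges separately on the rows and on the columns of the skew shapes. This requires two colorings $\sigma,\tau$ in place of one, and it produces a \emph{mixed product} $\Delta_{\sigma,\tau}$ of two skew Schur functions (Definition \ref{def:mixed}). For $\tau=\sigma$ it is a product of complementary minors, and for $\tau=-\sigma$ it is the image of that product under the $*$-operation. We prove the following.

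\begin{Thm}
\leavevmode
\begin{enumerate}
\item Let $M$ be a Jacobi-Trudi matrix as in Section \ref{sec:JT}. For any two colorings $\sigma,\tau$ of $M$,
\[ \Delta_{\sigma,\tau}\ \ge_s \sum_{\substack{m\ \mathrm{compatible}\\ \mathrm{with}\ \sigma\ \mathrm{and}\ \tau}}\imm_m(M). \]
\item For all skew shapes $\lambda/\alpha$ and $\mu/\beta$, we have $s_{\lambda^*/\alpha^*}\,s_{\mu^*/\beta^*}\ge_s s_{\lambda/\alpha}\,s_{\mu/\beta}$.
\end{enumerate}
\end{Thm}

Two geometric tools are borrowed. The degeneration in Section 3 is a case of the fusion of Mirkovi\'c-Vilonen cycles \cite{MV}. Guo, Kang, Liu and Xiong \cite{GKLX} recently used the fusion of two Schubert varieties and identified the resulting basis of cycles with the Temperley-Lieb basis. The determinants in Section 4 adapt Belkale's construction \cite{Bel} of linearly independent invariants from the points of a Schubert intersection. Our main new step is an estimate for the order of vanishing of these determinants after recoloring. Much of the work concerns strands that pass from one side of a matching to the other. These never occur for straight shapes, while for skew shapes they can account for the whole product.

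Section 2 sets up colorings, diagrams and mixed products. In Section 3 we attach a finite set to each diagram and use these sets to bound a product of complementary minors from above. In Section 4 we use the same sets to bound a mixed product from below. Section 5 combines the two bounds. In Sections 2 to 4, lemmas are stated where they are needed and proved in a closing subsection.

\section{Preliminaries}

Here we fix notation, define mixed products, and state the results that we quote.

\subsection{Jacobi-Trudi Matrices and Colorings}\label{sec:JT}

Call the elements of $[n]=\{1,\dots,n\}$ \textbf{sites}. Fix vectors $d,d'\in\{0,1,2\}^n$ with the same sum $k$, and put
\[ l=2n-k,\qquad N=\sum_j j\,(d_j-d'_j). \]
Let $M$ be the $k\times k$ matrix $(h_{i-j})$ in which the row index $i$ is used $d_i$ times and the column index $j$ is used $d'_j$ times, both in increasing order. There is a \textbf{left vertex} $j$ whenever $d_j=1$, and a \textbf{right vertex} $j'$ whenever $d'_j=1$.

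\begin{definition}
A \textbf{coloring} $\sigma$ consists of subsets $A_\sigma,B_\sigma,A'_\sigma,B'_\sigma$ of $[n]$ with $|A_\sigma|=|A'_\sigma|$, such that each $j$ lies in exactly $d_j$ of $A_\sigma,B_\sigma$ and in exactly $d'_j$ of $A'_\sigma,B'_\sigma$. A left vertex has sign $\sigma(j)=+1$ if $j\in A_\sigma$ and $\sigma(j)=-1$ if $j\in B_\sigma$. Right vertices get signs from $A'_\sigma,B'_\sigma$ in the same way. Reversing all signs gives the coloring $-\sigma$.
\end{definition}

For $A\subseteq[n]$, let $\lambda(A)$ be the partition with parts $\#\{j\in[n]\setminus A:j<a\}$ for $a\in A$. By the Jacobi-Trudi identity,
\[ \Delta_\sigma:=s_{\lambda(A_\sigma)/\lambda(A'_\sigma)}\;s_{\lambda(B_\sigma)/\lambda(B'_\sigma)} \]
is a product of two complementary minors of $M$. It is homogeneous of degree $N$, and involves only those $s_\nu$ for which $\nu$ fits in a $k\times l$ rectangle.

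\subsection{Complementary Minors and Diagrams}

Draw the rows of a $k\times k$ matrix $X$ as points down the left side of a rectangle, and the columns as points down the right side. Each non-crossing perfect matching $w$ of these $2k$ points has a Temperley-Lieb immanant $\imm_w(X)$. Given $I,J\subseteq[k]$ with $|I|=|J|$, give the sign $+$ to the rows in $I$ and the columns in $J$, and the sign $-$ to the others. A matching is \textbf{compatible} with these signs if every strand with both ends on one side joins opposite signs, and every strand between the two sides joins equal signs. This becomes the black and white convention of \cite{LRSW} after reversing the signs on the right. The next result is all we need to know about the immanants.

\begin{prop}[{\cite[Propositions 4.3 and 4.7]{RS}; see \cite[Section 2.4]{LRSW}}]\label{prop:RS}
For all $I,J\subseteq[k]$ with $|I|=|J|$,
\[ \det X_{I,J}\,\det X_{[k]\setminus I,[k]\setminus J}=\sum_{w\ \mathrm{compatible\ with}\ (I,J)}\imm_w(X). \]
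Viewed as a linear system in the unknowns $\imm_w(X)$, these equations have only one solution.
\end{prop}

\begin{definition}
A \textbf{diagram} $m$ is a non-crossing perfect matching of the left and right vertices. A strand with both ends on one side is an \textbf{arc}, and any other strand is a \textbf{through strand}. We write $m\sim\sigma$ if $m$ is compatible with the signs of $\sigma$.

Joining the two copies of each repeated row and each repeated column of $M$ extends $m$ to a non-crossing matching of $2k$ points. We denote its immanant by $\imm_m(M)$.
\end{definition}

\subsection{Mixed Products}\label{sec:mixed}

For $A,C\subseteq[n]$, let $\lambda_<(A,C)$ be the partition with parts $\#\{j\in[n]\setminus C:j<a\}$ for $a\in A$. Define $\lambda_\le(A,C)$ in the same way with $j\le a$. Both equal $\lambda(A)$ when $C=A$.

\begin{definition}\label{def:mixed}
The \textbf{mixed product} of two colorings is $\Delta_{\sigma,\tau}=s_{\lambda^+/\alpha^+}\,s_{\lambda^-/\alpha^-}$, where
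\[ \lambda^+=\lambda_<(A_\sigma,A_\tau),\quad \alpha^+=\lambda_<(A'_\sigma,A'_\tau),\quad
\lambda^-=\lambda_\le(B_\sigma,B_\tau),\quad \alpha^-=\lambda_\le(B'_\sigma,B'_\tau). \]
\end{definition}

Thus $\Delta_{\sigma,\sigma}=\Delta_\sigma$. At the other extreme we find the $*$-operation.

\begin{lemma}\label{lem:star}
If $|A|=|B|$, then $(\lambda(A),\lambda(B))^*=(\lambda_<(A,B),\lambda_\le(B,A))$.
\end{lemma}

\begin{example}
Let $A_\sigma=\{3,4\}$, $A'_\sigma=\{1,3\}$ and $B_\sigma=B'_\sigma=\{1,2\}$. Then $\Delta_\sigma=s_{22/1}=s_{21}$ and $\Delta_{\sigma,-\sigma}=s_1s_{21/1}=s_3+2s_{21}+s_{111}$. The two diagrams compatible with $\sigma$ are $\{14,23,2'3'\}$ and $\{23,12',43'\}$. If we exchange the colors of $2'$ and $3'$, only the first stays compatible, and the product of minors becomes $0$. So all of $\Delta_\sigma$ comes from the diagram with through strands.
\end{example}

We record a pair $(\sigma,\tau)$ by two words, whose letters are signed \textbf{particles} and signed \textbf{holes}. The \textbf{left word} has two letters for each site $j=1,\dots,n$ in turn:
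\begin{itemize}
\item if $d_j=2$, two particles, with signs $+$ and $-$;
\item if $d_j=0$, two holes, with signs $+$ and $-$;
\item if $d_j=1$, a particle of sign $\sigma(j)$ and a hole of sign $-\tau(j)$, with the particle first if and only if $\sigma(j)=+1$.
\end{itemize}
The \textbf{right word} is built from $d'$ by the same rule and is then \emph{reversed}. The two words have the same number $k_\pm$ of particles of sign $\pm$, and the same number $l_\pm$ of holes of sign $\pm$.

A \textbf{position} is a pair $(p,q)$ formed by a particle and a hole of equal sign in one word. It is \textbf{forbidden} if $p$ precedes $q$.

\begin{lemma}\label{lem:shapes}
For each particle of sign $\pm$, count the forbidden positions containing it. In the left word these numbers are the parts of the complement $(\lambda^\pm)^c$ of $\lambda^\pm$ in the $k_\pm\times l_\pm$ rectangle. In the right word they are the parts of $\alpha^\pm$.
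\end{lemma}

\subsection{Schubert Varieties}

Let $W$ be a vector space of dimension $2n$ over an algebraically closed field of characteristic zero, let $E$ be a complete flag in $W$, and let $\nu$ fit in a $k\times l$ rectangle. The Schubert cell $\Omega^\circ_\nu(E)$ consists of the $k$-dimensional subspaces $V$ for which $\dim(V\cap E_i)$ jumps at the indices $i=l+j-\nu_j$, for $j\in[k]$. It has codimension $|\nu|$, and its closure is $\Omega_\nu(E)$. For $V,\tV\in\Omega_\nu^\circ(E)$, a linear map $\varphi:V\to W/\tV$ \textbf{respects} $E$ if it sends each $V\cap E_i$ into the image of $E_i$.

We use three standard facts; see \cite{Ful} and \cite{Kle}.
\begin{enumerate}[label=(S\arabic*)]
\item The tangent space of $\Omega^\circ_\nu(E)$ at $V$ consists of the maps $V\to W/V$ which respect $E$. Let $\xi_1,\dots,\xi_k$ be a basis of $V$ adapted to the flag induced by $E$, and let $\eta_1,\dots,\eta_l$ be a basis of $(W/\tV)^*$ adapted to the dual of the induced flag. Then $\varphi:V\to W/\tV$ respects $E$ if and only if $\eta_i(\varphi(\xi_j))=0$ whenever $i\le\nu_j$.

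\item (Kleiman) If a connected algebraic group acts transitively on a variety, then a general translate of a smooth locally closed subvariety meets another given one transversally.

\item Let $W=W^+\oplus W^-$, where each summand has a basis indexed by $[n]$, and hence two opposite flags, spanned by the basis vectors of index $\le j$ and of index $\ge j$. Let $\Pi_\sigma$ be the set of subspaces $V^+\oplus V^-$ such that $V^+\subseteq W^+$ has jump sets $A_\sigma,A'_\sigma$ for these flags, and $V^-\subseteq W^-$ has jump sets $B_\sigma,B'_\sigma$. If $|\nu|=N$ and $E$ is general, then $|\Pi_\sigma\cap\Omega^\circ_\nu(E)|=\langle\Delta_\sigma,s_\nu\rangle$.
\end{enumerate}
For (S3), note that $\Pi_\sigma$ is a product of two open Richardson varieties, and that Schubert classes pull back along the direct sum map by the coproduct of Schur functions.

\subsection{Proofs of Lemmas in Section 2}

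\begin{proof}[Proof of Lemma \ref{lem:star}]
Let $r=|A|$, $\lambda=\lambda(A)$ and $\mu=\lambda(B)$. The elements of $A$ are $a_i=\lambda_i+r+1-i$, and those of $B$ are $b_j=\mu_j+r+1-j$. The number of sites outside $B$ and less than $a_i$ is $a_i-1-r+\#\{j:b_j\ge a_i\}=\lambda_i^*$. The number of sites outside $A$ and at most $b_j$ is $b_j-r+\#\{i:a_i>b_j\}=\mu_j^*$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:shapes}]
In the left word, the $+$ particles sit at the sites in $A_\sigma$ and the $+$ holes at the sites outside $A_\tau$. If two of them share a site, the particle comes first. So the parts of $\lambda^+$ count the $+$ holes preceding each $+$ particle. For the sign $-$, a hole sharing a site with a particle comes first, and we obtain $\lambda^-$. The forbidden positions use the remaining holes. In the right word, the reversal exchanges the roles of the preceding and the remaining holes.
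\end{proof}

\section{An Upper Bound for Products of Complementary Minors}

Fix a partition $\nu$ of $N$ which fits in a $k\times l$ rectangle. We will construct a finite set $X_m(\nu)$ for every diagram $m$, with no reference to a coloring, and prove the following.

\begin{thm}\label{thm:upper}
For every coloring $\sigma$, we have $\displaystyle\langle\Delta_\sigma,s_\nu\rangle\le\sum_{m\sim\sigma}|X_m(\nu)|$.
\end{thm}

\subsection{Half Diagrams and Submodules}

Let $R=\C[t]/(t^2)$ and $W=R^n$. Let $W_j$ and $W'_j$ be the submodules generated by the standard basis vectors of index $\le j$ and $\ge j$, respectively. Let $\bB,\bB'$ be the stabilizers of these two flags in $\bG=\GL_n(R)$. An $R$-basis $e_1,\dots,e_n$ is \textbf{adapted} if $e_1,\dots,e_j$ generate $W_j$ for all $j$. The \textbf{homology} of a finite $R$-module $U$ is $H(U)=\ker t/\operatorname{im}t$; it vanishes exactly when $U$ is free.

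\begin{definition}
A \textbf{half diagram} $u$ consists of a multiplicity vector $\bar d\in\{0,1,2\}^n$ with sum $k$, and a partition of $\{j:\bar d_j=1\}$ into pairs, called \textbf{arcs}, and singletons, called \textbf{rays}. Let $\crs(u)$ be the number of crossing pairs of arcs, plus the number of pairs formed by an arc and a ray between its ends.

A site $j$ is \textbf{full} if $\bar d_j=2$ and \textbf{empty} if $\bar d_j=0$. The \textbf{particle blocks} of $u$ are its arcs, full sites and rays. The \textbf{hole blocks} are its arcs, empty sites and rays. A block which is not a ray is called \textbf{free}.
\end{definition}

Given an adapted basis, attach vectors $v_a$ and $w_b$ to the particle blocks $a$ and the hole blocks $b$ as follows.
\[
\begin{array}{c|cccc}
 & \text{arc } i<j & \text{full site } j & \text{empty site } j & \text{ray } j\\ \hline
v_a & e_i+te_j & e_j & & te_j\\
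w_b & e_j & & e_j & e_j
\end{array}
\]
Then $V=\bigoplus_aRv_a$ is a submodule of dimension $k$, and $Q=W/V=\bigoplus_bRw_b$. Free blocks give free summands. Rays give one-dimensional summands, whose generators form bases of $H(V)$ and $H(Q)$.

Write $V_j=V\cap W_j$, and let $Q_j$ be the image of $W_j$ in $Q$. These filtrations split along the blocks, and $\dim V_j/V_{j-1}=\bar d_j$. The images of the spaces $H(V_j)$ form a complete flag in $H(V)$, spanned by the rays in increasing order.

Let $Z_u$ be the set of all $V$ obtained in this way from $u$. It is a single $\bB$-orbit. The first claim below is a version of Barannikov's normal form for filtered complexes \cite{Bar}.

\begin{lemma}\label{lem:normal}
Every $k$-dimensional submodule of $W$ lies in some $Z_u$. Those with $\dim H(V)=\rho$, if there are any, form a single $\bG$-orbit $Y_\rho$ of dimension $(kl-\rho^2)/2$. The stabilizer of $V$ in $\bG$ maps onto $\GL(H(V))$.
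\end{lemma}

Let $V,\tV\in Z_u$ and $Q=W/\tV$. An $R$-linear map $\varphi:V\to Q$ is \textbf{lowering} if $\varphi(V_j)\subseteq Q_{j-1}$ for all $j$. We write $\varphi_{ab}:Rv_a\to Rw_b$ for its components.

\begin{lemma}\label{lem:tangent}
Let $u$ be a half diagram with $\rho$ rays.
\begin{enumerate}[(a)]
\item We have $\dim Z_u=\sum_j j\bar d_j-k/2-k^2/4-\rho^2/4-\crs(u)$.
\item Suppose $\crs(u)=0$, and let $V,\tV\in Z_u$. An $R$-linear map $\varphi:V\to W/\tV$ is lowering and zero on homology if and only if
\begin{itemize}
\item $\varphi_{ab}=0$ when $a,b$ are both rays, or when $a$ lies entirely before $b$; and
\item $\varphi_{ab}(v_a)\in\C\,tw_b$ when $a,b$ are free and are nested or equal.
\end{itemize}
For $\tV=V$, these maps form the tangent space of $Z_u$ at $V$.
\end{enumerate}
\end{lemma}

Reversing the order of the sites and using the flag $W'$ gives $\bB'$-orbits $Z'_{u'}$, a second notion of lowering, and a second flag in $H(V)$. We refer to the two versions as \textbf{left} and \textbf{right}.

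\begin{lemma}\label{lem:transverse}
Let $u,u'$ have multiplicity vectors $\bar d,\bar d'$ and $\rho$ rays each. Then $Z_u$ and $Z'_{u'}$ meet transversally in $Y_\rho$, with expected dimension
\[ \dim Z_u+\dim Z'_{u'}-\dim Y_\rho=\sum_j j(\bar d_j-\bar d'_j)-\crs(u)-\crs(u'). \]
The points $V$ of the intersection at which the left and right flags in $H(V)$ are not opposite form a subset of smaller dimension.
\end{lemma}

\subsection{The Sets $X_m(\nu)$}

There are finitely many half diagrams. By (S2), we may fix a complete flag $E$ of the complex vector space $W$ whose Schubert cells meet every $Z_u\cap Z'_{u'}$ transversally. We also require that $\Omega_\nu(E)$ miss each exceptional subset in Lemma \ref{lem:transverse} of dimension less than $N$.

Cutting the through strands of a diagram $m$ leaves two half diagrams $u,u'$. They have multiplicity vectors $d,d'$, equally many rays, and $\crs(u)=\crs(u')=0$. Every such pair comes from exactly one diagram.

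\begin{definition}
With this notation, $X_m(\nu)=Z_u\cap Z'_{u'}\cap\Omega_\nu(E)$.
\end{definition}

By Lemma \ref{lem:transverse} and the choice of $E$, this is a finite subset of $\Omega^\circ_\nu(E)$, and at each of its points the two flags in $H(V)$ are opposite.

\begin{lemma}\label{lem:rigid}
Let $V\in X_m(\nu)$.
\begin{enumerate}[(a)]
\item The left and right adapted bases for $V$ can be chosen so that the two ends of each through strand give the same class in $H(V)$ and the same class in $H(W/V)$.
\item An $R$-linear map $V\to W/V$ which is left lowering, right lowering, and respects $E$ is zero.
\end{enumerate}
\end{lemma}

\subsection{Proof of Theorem \ref{thm:upper}}

Let $\KK$ be the field of Puiseux series in $z$ over $\C$. Let $\cO$ be either the valuation ring of $\KK$ or $\C[[z]]$; we use the first here and the second in Section 4. Put $\cR=\cO[t]/(t^2-z^2)$. A \textbf{lattice} is an $\cR$-module $L$ which is free of finite rank over $\cO$. Its reduction $\overline L$ modulo the maximal ideal of $\cO$ is an $R$-module. Let $\chi(L)$ be the multiplicity of the eigenvalue $z$ of $t$ on $L$, minus that of $-z$.

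\begin{lemma}\label{lem:trace}
If a map of lattices $L\to L'$ induces an isomorphism $H(\overline L)\to H(\overline{L'})$, then $\chi(L)=\chi(L')$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
Let $\cW=\cR^n$, with its two standard flags $\cW_j,\cW'_j$. The space $\cW\otimes\KK$ is the sum of the two eigenspaces $W^\pm$ of $t$. We get bases of these by multiplying the standard basis by $t\pm z$. For a subspace $U\subseteq\cW\otimes\KK$, the module $U\cap\cW$ is an $\cO$-direct summand of $\cW$. We write $\overline U\subseteq W$ for its reduction.

The flags over $\KK$ which reduce to $E$ are Zariski dense, so we may choose one, $\mathcal E$, to which (S3) applies. It suffices to show that $U\mapsto\overline U$ maps $\Pi_\sigma\cap\Omega^\circ_\nu(\mathcal E)$ injectively into $\bigcup_{m\sim\sigma}X_m(\nu)$. Fix $U$ in the former set, and write $\cV=U\cap\cW$ and $V=\overline U$.

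\textbf{Step 1: $V$ lies in some $X_m(\nu)$.} The space $V$ is a submodule of $W$ and belongs to $\Omega_\nu(E)$. By Lemma \ref{lem:normal} it lies in some $Z_u\cap Z'_{u'}$, say with multiplicity vectors $\bar d,\bar d'$. Dimensions of intersections can only grow under reduction, so $\bar d_1+\dots+\bar d_j\ge d_1+\dots+d_j$ for all $j$. Hence $\sum j\bar d_j\le\sum jd_j$, with equality only if $\bar d=d$. In the same way $\sum j\bar d'_j\ge\sum jd'_j$, with equality only if $\bar d'=d'$.

Since $Z_u\cap Z'_{u'}$ meets $\Omega_\nu(E)$, its dimension is at least $N$. Lemma \ref{lem:transverse} now forces $\bar d=d$, $\bar d'=d'$ and $\crs(u)=\crs(u')=0$. Thus $V\in X_m(\nu)$ for a diagram $m$.

In particular, $\dim(U\cap F)=\dim(V\cap\overline F)$ for each member $F$ of any of the three flags. By comparing dimensions, we see that
\begin{equation}\label{eq:reduce}
U\cap F\ \text{ reduces to }\ V\cap\overline F,\qquad (F+U)/U\ \text{ reduces to }\ (\overline F+V)/V.
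\end{equation}

\textbf{Step 2: $m\sim\sigma$.} Put $\cV_j=\cV\cap\cW_j$ and $\cV'_j=\cV\cap\cW'_j$. Then $\chi(\cV_j)$ is the sum of the signs of the left vertices $\le j$, and $\chi(\cV'_j)$ is the sum of the signs of the right vertices $\ge j$.

If $i<j$ is a left arc, then $V_j/V_{i-1}$ is free, so $\chi(\cV_{i-1})=\chi(\cV_j)$ by \eqref{eq:reduce} and Lemma \ref{lem:trace}. The signs from $i$ to $j$ therefore sum to zero. By induction on $j-i$, every left arc joins opposite signs. The same holds on the right.

Let the through strands join $i_1<\dots<i_\rho$ to $j_1'<\dots<j_\rho'$. For $0\le s\le\rho$, consider $\cV_{i_s}\oplus\cV'_{j_{s+1}}\to\cV$, where a summand with an undefined index is zero. No ray lies under an arc, and the two flags in $H(V)$ are opposite, so this map induces an isomorphism on the homology of the reductions. Hence
\[ \sigma(i_1)+\dots+\sigma(i_s)+\sigma(j'_{s+1})+\dots+\sigma(j'_\rho)=\chi(\cV) \]
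for every $s$. Subtracting consecutive equations gives $\sigma(i_s)=\sigma(j'_s)$.

\textbf{Step 3: injectivity.} Suppose a second point $\widetilde U\ne U$ also reduces to $V$. The natural map $U\to(\cW\otimes\KK)/\widetilde U$ is nonzero, commutes with $t$, and respects $\mathcal E$. It is lowering for both standard flags, because all points of $\Pi_\sigma$ induce the same subspaces in the graded pieces of these flags. Write its matrix in $\cO$-bases of $\cV$ and $\cW/(\widetilde U\cap\cW)$, divide by an entry of least order, and reduce. We obtain a nonzero $R$-linear map $V\to W/V$. By \eqref{eq:reduce}, it is lowering on both sides and respects $E$. This contradicts Lemma \ref{lem:rigid}(b).
\end{proof}

\subsection{Proofs of Lemmas in Section 3}

\begin{proof}[Proof of Lemma \ref{lem:normal}]
Suppose that $V_{j-1}\subseteq W_{j-1}$ has the required form in an adapted basis $e_1,\dots,e_{j-1}$. The quotient $V_j/V_{j-1}$ is an ideal of $R$. If it is $0$, extend the basis arbitrarily. If it is $R$, choose $e_j\in V_j$.

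Otherwise $V_j=V_{j-1}+\C(te_j+x)$, where $x\in W_{j-1}$ and $tx\in V_{j-1}$. Modulo $V_{j-1}+tW_{j-1}$, the vector $x$ is a complex linear combination of the $e_i$ at rays $i$. After changing $e_j$, we may assume that $x$ is such a combination. If $x=0$, make $j$ a ray. If not, let $i$ be the largest ray occurring in $x$, replace $e_i$ by $x$, and join $i$ to $j$ by an arc. This proves the first claim by induction.

Now forget the flag and replace $e_i$ by $e_i+te_j$ for each arc. Then $V$ is generated by $(k-\rho)/2$ basis vectors, together with $t$ times $\rho$ other basis vectors. This gives transitivity and the claim on stabilizers. A tangent vector to the orbit sends each generator of the first kind to an arbitrary element of $Q$, and each of the second kind to an arbitrary element of $tQ$. The dimension is thus $l(k-\rho)/2+\rho(l-\rho)/2=(kl-\rho^2)/2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:tangent}]
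(a) An element of the Lie algebra of $\bB$ sends each $e_j$ to an arbitrary element of $W_j$. So the tangent space of $Z_u$ consists of the $R$-linear maps which send $v_a$ into $Q_i+tQ_j$ for an arc $i<j$, into $Q_j$ for a full site $j$, and into $tQ_j$ for a ray $j$. It is a direct sum over pairs $(a,b)$, with the dimensions listed in the table below.

Place $\bar d_j$ particles and $2-\bar d_j$ holes at site $j$. Each free block owns two of these, and each ray owns one. Give a (particle, hole) pair the weight $\frac12$ if the hole is at an earlier site, $\frac14$ if it is at the same site, and $0$ otherwise. The last column shows the weight belonging to $(a,b)$.
\[
\begin{array}{l|c|c}
\text{blocks } a,b \text{ (not both rays)} & \text{dimension} & \text{weight}\\ \hline
b \text{ entirely before } a,\ \text{both free} & 2 & 2\\
b \text{ entirely before } a,\ \text{one a ray} & 1 & 1\\
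a \text{ entirely before } b & 0 & 0\\
\text{both free, nested or equal} & 1 & 1\\
\text{crossing arcs, } b \text{ starting first} & 1 & 3/2\\
\text{crossing arcs, } a \text{ starting first} & 0 & 1/2\\
\text{a ray under an arc} & 0 & 1/2
\end{array}
\]
Pairs of rays have dimension $0$ and total weight $\rho^2/4$. Each configuration counted by $\crs(u)$ occurs as $(a,b)$ in two ways, and each time the dimension is $\frac12$ less than the weight. Part (a) follows, since the total weight is
\[ \frac12\sum_{i<j}(2-\bar d_i)\bar d_j+\frac14\sum_j\bar d_j(2-\bar d_j)=\sum_jj\bar d_j-\frac k2-\frac{k^2}4. \]

(b) Being lowering and being zero on homology can both be tested on components. The latter says that the components between rays vanish.

Suppose $a$ and $b$ are free, with ends $i\le j$ and $i_1\le j_1$. The vectors $v_a,tv_a,w_b,tw_b$ enter the filtrations at $j,i,j_1,i_1$, respectively. So $v_a\mapsto(x+yt)w_b$ is lowering if and only if $x\neq0$ implies $i_1<i$ and $j_1<j$, and $y\ne0$ implies $i_1<j$. As there are no crossings, $x$ may be nonzero exactly when $b$ lies entirely before $a$, and $y$ may be nonzero unless $a$ lies entirely before $b$.

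If exactly one block is a ray, then one block lies entirely before the other, and a nonzero component is lowering exactly when $b$ comes first. This proves the description. It agrees with the tangent space found in (a).
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:transverse}]
By (S2), $Z_u$ and $gZ'_{u'}$ meet transversally for general $g\in\bG$. Now consider the variety of triples $(V,V',g)\in Z_u\times Z'_{u'}\times\bG$ with $gV'=V$. Each fiber over $Z_u\times Z'_{u'}$ is a coset of a stabilizer, and that stabilizer maps onto $\GL(H(V))$. Hence the triples for which the flags $W_\bullet$ and $gW'_\bullet$ induce non-opposite flags in $H(V)$ have positive codimension. For general $g$, they form a set of dimension less than $\dim Z_u+\dim Z'_{u'}-\dim Y_\rho$.

The set $\bB\bB'$ is open and dense in $\bG$, so both conclusions hold for some $g=bb'$. Translating by $b^{-1}$ gives them for $g=1$. The dimension formula follows from Lemmas \ref{lem:normal} and \ref{lem:tangent}(a), with $j$ replaced by $n+1-j$ on the right.
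\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:rigid}]
(a) Two opposite flags have a common basis $\gamma_1,\dots,\gamma_\rho$, whose initial segments span the left flag and whose final segments span the right flag. A triangular change among the basis vectors $e_j$ at rays preserves the form of $V$. We may therefore arrange that both ends of the $s$-th through strand give the class $\gamma_s$.

Let $e,e'$ be the basis vectors at these two ends. Then $te-te'=tv$ for some $v\in V$, so $e-e'-v\in tW$. Thus $e$ and $e'$ have the same class in $H(W/V)$.

(b) In the bases from (a), the induced map on homology is both strictly upper and strictly lower triangular, so it vanishes. By Lemma \ref{lem:tangent}(b) and (S1), the map is tangent to $Z_u$, to $Z'_{u'}$ and to $\Omega^\circ_\nu(E)$. It is zero by Lemma \ref{lem:transverse} and the choice of $E$.
\end{proof}

\section{A Lower Bound for Mixed Products}

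We keep $\nu$ and the sets $X_m(\nu)$ from Section 3. The goal of this section is the opposite inequality, now for two colorings.

\begin{thm}\label{thm:lower}
For all colorings $\sigma,\tau$, we have $\displaystyle\langle\Delta_{\sigma,\tau},s_\nu\rangle\ge\sum_{m\sim\sigma,\ m\sim\tau}|X_m(\nu)|$.
\end{thm}

Let $\cX$ be the set of pairs $(m,V)$ with $m\sim\sigma$, $m\sim\tau$ and $V\in X_m(\nu)$. We may assume that $\cX$ is nonempty. We will deform $V$ according to $\sigma$, and separately deform $W/V$ according to $\tau$. This leads to a square matrix indexed by $\cX$ whose rank is at most $\langle\Delta_{\sigma,\tau},s_\nu\rangle$. We then show that the matrix is invertible. Throughout, $\cO=\C[[z]]$ and $K=\C((z))$.

\subsection{A Matrix of Determinants}

Consider the two words of $(\sigma,\tau)$ from Section \ref{sec:mixed}. A diagram compatible with $\sigma$ and $\tau$ divides the particles of each word into particle blocks, and the holes into hole blocks. A free block consists of two letters of opposite signs, and a ray consists of one letter. The particles at the two ends of a through strand have equal signs, and so do the holes.

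For each $(m,V)\in\cX$, choose bases as in Lemma \ref{lem:rigid}(a).

\begin{lemma}\label{lem:lift}
There is a lattice $\cV$ with reduction $V$, together with lifts of the left generators $v_a$ and of the right generators $v_a$, such that on each side $\cV=\bigoplus_a\cR v_a$. Here $\cR v_a\cong\cR$ for a free block, and $tv_a=\pm zv_a$ for a ray whose particle has sign $\pm$. Likewise there is a lattice $\cQ$ with reduction $W/V$, for the generators $w_b$ and the signs of the holes.
\end{lemma}

To a particle of sign $\pm$ in a block $a$, attach the vector $(t\pm z)v_a$ if $a$ is free, and $v_a$ if $a$ is a ray. Each word then gives a basis of $\cV\otimes K$ consisting of eigenvectors of $t$. The holes give two eigenbases of $\cQ\otimes K$ in the same way. We also lift the bases in (S1) arbitrarily to $\cO$-bases $\xi_j$ of $\cV$ and $\eta_i$ of the dual of $\cQ$.

Now take two elements $(m,V)$ and $(\tm,\tV)$ of $\cX$. Let $\cV$ be the lattice lifting $V$, and let $\cQ$ be the lattice lifting $W/\tV$. From here on, particle blocks come from $m$ and hole blocks come from $\tm$. Put $\cH=\Hom_\cR(\cV,\cQ)$.

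An element $\varphi\in\cH\otimes K$ preserves eigenspaces. In the eigenbases of either word, it therefore has one matrix entry for each position of that word. Consider the following linear forms on $\cH\otimes K$, listed in an order fixed once and for all:
\begin{equation}\label{eq:forms}
\text{the entries at the forbidden positions of both words, and }\ \eta_i(\varphi(\xi_j))\ \text{ for } i\le\nu_j.
\end{equation}

\begin{lemma}\label{lem:count}
\leavevmode
\begin{enumerate}[(a)]
\item Let $\tm=m$, and let $a,b$ be a particle block and a hole block in one word, not both rays. The positions between them are all forbidden if $a$ lies entirely before $b$, and none is forbidden if $b$ lies entirely before $a$. Otherwise $a,b$ are free and nested or equal, and exactly one of their two positions is forbidden.
\item Let $\tm=m$. A position between two through strands is forbidden in exactly one of the two words.
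\item The number of forms in \eqref{eq:forms} is $k_+l_++k_-l_-=\dim_K\cH\otimes K$.
\end{enumerate}
\end{lemma}

\begin{definition}
Let $\theta\in K$ be the determinant of the forms \eqref{eq:forms}, using the entries at all positions of the left word as coordinates. Let $\Theta$ be the $\cX\times\cX$ matrix with the entry $\theta$ in row $(m,V)$ and column $(\tm,\tV)$.
\end{definition}

\begin{lemma}\label{lem:rank}
The rank of $\Theta$ is at most $\langle\Delta_{\sigma,\tau},s_\nu\rangle$.
\end{lemma}

\subsection{Orders of Vanishing}

Fix one of the two words. The components of an element of $\cH$ have the following forms, with $x,y\in\cO$ arbitrary.
\begin{equation}\label{eq:table}
\begin{array}{l|l|l|l}
a & b & \text{image of } v_a & \text{entries}\\ \hline
\text{free} & \text{free} & (x+yt)w_b & x+zy,\ \ x-zy\\
\text{free} & \text{ray of sign }\pm & xw_b & \pm2zx\\
\text{ray of sign }\pm & \text{free} & x(t\pm z)w_b & x\\
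\text{ray of sign }\pm & \text{ray of sign }\pm & xw_b & x
\end{array}
\end{equation}
Components between rays of opposite signs vanish. The parameters $x,y$, taken over all $(a,b)$, are $\cO$-coordinates on $\cH$. In particular, $\cH/z\cH$ embeds in $\Hom_R(V,W/\tV)$, and its image contains every map which is zero on homology.

We \textbf{normalize} the list \eqref{eq:forms} as follows. Whenever both $x+zy$ and $x-zy$ are forbidden, replace them by $x$ and $y$. Whenever $\pm2zx$ is forbidden, replace it by $x$. Each replacement lowers the order of the determinant by one. The number of replacements in a word is
\[ e=\#\{(a,b): a\text{ is free and all positions between } a \text{ and } b\text{ are forbidden}\}. \]

To evaluate $e$, say that a free particle block and a free hole block \textbf{cross} if their letters alternate. Call the crossing \textbf{even} if the first letters of the two blocks have equal signs. Say that a ray is \textbf{covered} by a free block of the other kind if its letter lies between the two letters of that block. Put
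\[ \pi=\tfrac12\,\#\{\text{even crossings}\}+\tfrac14\,\#\{\text{pairs formed by a ray and a block covering it}\}, \]
and let $\kappa$ be the number of forbidden positions between two rays.

\begin{lemma}\label{lem:weights}
For each word there are rational-valued functions $f_1,f_2$ on diagrams such that $e=f_1(m)+f_2(\tm)+\pi-\kappa/2$.
\end{lemma}

\begin{lemma}\label{lem:order}
If $m=\tm$, then $\pi=0$ in both words. There is a total order $\succ$ on diagrams such that, if $m\ne\tm$ and $\pi=0$ in both words, then $m\succ\tm$.
\end{lemma}

\subsection{Proof of Theorem \ref{thm:lower}}

\begin{proof}
Write $e,\pi,\kappa$ for the quantities of the left word, and $e',\pi',\kappa'$ for those of the right word. Let $m$ and $\tm$ have $\rho$ and $\trho$ through strands. Let $\delta\in\cO$ be the determinant of the normalized forms in an $\cO$-basis of $\cH$.

By \eqref{eq:table}, the determinant of all the left entries in such a basis has order equal to the number of pairs $(a,b)$ with $a$ free. This number is $(k-\rho)(l+\trho)/4$, so
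\[ \ord\theta=e+e'-\frac{(k-\rho)(l+\trho)}4+\ord\delta. \]
Let $g$ be the number of positions between two rays in one word. The signs of the particle rays sum to $k_+-k_-$, and those of the hole rays sum to $l_+-l_-$. Hence $2g=\rho\trho+(k_+-k_-)(l_+-l_-)$. Apply Lemma \ref{lem:weights} and collect the terms which depend on only one diagram. We obtain functions $F_1,F_2$ with
\begin{equation}\label{eq:main}
\ord\theta-F_1(m)-F_2(\tm)=\pi+\pi'+\Big(\ord\delta-\frac{\kappa+\kappa'-g}2\Big).
\end{equation}

\textbf{Claim 1.} The term in parentheses is nonnegative.

Modulo $z$, an entry between two rays is a matrix entry of the induced map $H(V)\to H(W/\tV)$. By Lemma \ref{lem:rigid}(a), the left and right entries for the same two through strands are congruent modulo $z$. At least $\kappa+\kappa'-g$ such entries are forbidden in both words, and each contributes a factor $z$ to $\delta$ after a row subtraction. So $\ord\delta\ge\max(0,\kappa+\kappa'-g)$, which proves the claim.

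\textbf{Claim 2.} If $m=\tm$, then \eqref{eq:main} is zero for $V=\tV$ and positive for $V\ne\tV$.

Here $\pi=\pi'=0$ by Lemma \ref{lem:order}, and $\kappa+\kappa'=g$ by Lemma \ref{lem:count}(b). So \eqref{eq:main} equals $\ord\delta$. This is positive exactly when the normalized forms have a common nonzero solution $\varphi\in\cH/z\cH$.

By Lemma \ref{lem:count}(b), the forms between rays say that $\varphi$ is zero on homology. By Lemma \ref{lem:count}(a) and \eqref{eq:table}, the other forms of a word say that $\varphi_{ab}=0$ when $a$ lies entirely before $b$, and that $x=0$ when $a,b$ are free and nested or equal. By Lemma \ref{lem:tangent}(b) and (S1), the solutions are therefore the $R$-linear maps $V\to W/\tV$ which are zero on homology, are lowering on both sides, and respect $E$.

If $V=\tV$, the only solution is zero, by Lemma \ref{lem:rigid}(b). If $V\ne\tV$, the natural map $V\to W\to W/\tV$ is a nonzero solution. Indeed, it respects $E$, and it is zero on homology because $H(W)=0$. It is left lowering because $V$ and $\tV$ induce the same ideal in $W_j/W_{j-1}\cong R$, namely the only one of dimension $d_j$. It is right lowering for the same reason. This proves the claim.

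Now multiply row $(m,V)$ of $\Theta$ by $z^{-F_1(m)}$ and column $(\tm,\tV)$ by $z^{-F_2(\tm)}$, working over $\KK$. By Claim 1, all entries have nonnegative order. By Claims 1 and 2 and Lemma \ref{lem:order}, the diagonal entries have order zero, and an off-diagonal entry can have order zero only if $m\succ\tm$. The reduced matrix is thus triangular with nonzero diagonal. Hence $\Theta$ has rank $|\cX|$, and Lemma \ref{lem:rank} finishes the proof.
\end{proof}

\subsection{Proofs of Lemmas in Section 4}

\begin{proof}[Proof of Lemma \ref{lem:lift}]
Define $\cV$ to be the direct sum prescribed by the left blocks, and identify its reduction with $V$. Lift the generators of the free right blocks arbitrarily.

The generator of a right ray has the form $v+tx$, where $v$ is the generator at the left end of the same strand and $x\in V$. Both ends have the same sign $\pm$. Lift $x$ arbitrarily, and lift the generator to $v+(t\pm z)x$. On this vector $t$ acts by $\pm z$.

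These lifts define a map to $\cV$ from the direct sum prescribed by the right blocks. It is an isomorphism modulo $z$, and hence an isomorphism. The construction of $\cQ$ is identical.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:count}]
(a) The first assertion is immediate. In the remaining case the blocks are free and nested or equal, since $m$ is non-crossing. If they come from the same arc, then $\sigma$ has opposite signs at its ends, so the particle comes first at exactly one end. Thus in every case the two letters of one block lie between the two letters of the other. Exactly one position is then forbidden.

(b) Through strands do not cross, and $\sigma$ agrees at their two ends. So the letters at rays occur in the same order in both words before the right word is reversed, and in opposite orders afterwards.

(c) The count does not involve the diagrams, so we may compute it with $\tm=m$. Let $m$ have halves $u,u'$ and $\rho$ through strands, and let $g$ be the number of positions between rays in one word. The other positions of that word number $(kl-\rho^2)/2=\dim Y_\rho$. By (a) and Lemma \ref{lem:tangent}(b), exactly $\dim Z_u$ of these are not forbidden on the left, and exactly $\dim Z'_{u'}$ on the right. By (b) and Lemma \ref{lem:transverse}, the list \eqref{eq:forms} has
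\[ 2\dim Y_\rho-\dim Z_u-\dim Z'_{u'}+g+N=\dim Y_\rho+g \]
members. This is the number of positions in one word.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:rank}]
Use the left eigenbases to identify every $\cV\otimes K$ with one space $U=U^+\oplus U^-$, and every $\cQ\otimes K$ with one space $T=T^+\oplus T^-$. The dual of $\cH\otimes K$ becomes
\[ D=U^+\otimes(T^+)^*\ \oplus\ U^-\otimes(T^-)^*, \]
a quotient of $U\otimes T^*$. The number $\theta$ is the exterior product of the forms \eqref{eq:forms} in the line $\bigwedge^{\mathrm{top}}D$. The group $\Gamma=\GL(U^+)\times\GL(U^-)$ acts on this line by $\det^{l_+}\otimes\det^{l_-}$.

Divide the forms into five groups: one for each word and sign, and one for $\nu$. By Lemma \ref{lem:shapes}, each group consists of the images in $D$ of tensors $x_j\otimes y_i$ with $i\le\gamma_j$, where $\gamma$ is one of $(\lambda^+)^c,\alpha^+,(\lambda^-)^c,\alpha^-,\nu$. The vectors $x_j$ form a basis of $U^+$, $U^-$ or $U$ and depend only on the row of $\Theta$. The covectors $y_i$ depend only on the column.

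Let $\gamma'$ be the conjugate partition. The tensor $\bigotimes_i(x_1\wedge\dots\wedge x_{\gamma'_i})$ is a highest weight vector, and lies in the Cartan component $S_\gamma$ of a tensor product of exterior powers. The exterior product of the group is the image of this tensor under a $\Gamma$-equivariant linear map which depends only on the $y_i$.

It follows that $\theta=\Phi(x)$, where the row determines an element
\[ x\in S:=S_{(\lambda^+)^c}U^+\otimes S_{\alpha^+}U^+\otimes S_{(\lambda^-)^c}U^-\otimes S_{\alpha^-}U^-\otimes S_\nu U \]
and the column determines $\Phi\in\Hom_\Gamma(S,\det^{l_+}\otimes\det^{l_-})$. The rank of $\Theta$ is at most the dimension of this last space. We have
\[ (S_{(\lambda^\pm)^c}U^\pm)^*\otimes{\det}^{l_\pm}\cong S_{\lambda^\pm}U^\pm,\qquad S_\nu U\cong\bigoplus_{\beta,\gamma}(S_\beta U^+\otimes S_\gamma U^-)^{\oplus c^\nu_{\beta\gamma}}, \]
where the $c$'s are Littlewood-Richardson coefficients. So that dimension is
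\[ \sum_{\beta,\gamma}c^\nu_{\beta\gamma}\,c^{\lambda^+}_{\alpha^+\beta}\,c^{\lambda^-}_{\alpha^-\gamma}=\langle\Delta_{\sigma,\tau},s_\nu\rangle.\qedhere \]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:weights}]
Give a letter the value $c=1$ if it is the first letter of a free block, $c=-1$ if it is the second, and $c=0$ if it is a ray. For a particle $p$ and a hole $q$, let $[p,q]$ be $1$ if their signs agree and $0$ otherwise. When $p$ precedes $q$, put
\[ \omega(p,q)=\frac{c(q)-c(p)}4+[p,q]\,\frac{1+|c(p)|-|c(q)|}2. \]
The word and its signs are fixed, while $c(p)$ depends only on $m$ and $c(q)$ only on $\tm$. So the sum of all the $\omega(p,q)$ has the form $f_1(m)+f_2(\tm)$.

We compare this sum with $e$, one pair of blocks at a time. In the table, $a$ has letters $p,p'$, or only $p$ if it is a ray. Likewise $b$ has letters $q,q'$, or only $q$.
\[
\begin{array}{l|c|c}
\text{order of the letters} & \text{contribution to } e & \text{sum of }\omega\\ \hline
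p\,p'\,q\,q' & 1 & 1\\
q\,q'\,p\,p',\quad p\,q\,q'\,p',\quad q\,p\,p'\,q' & 0 & 0\\
p\,q\,p'\,q' & [p,q] & [p,q]/2\\
q\,p\,q'\,p' & 0 & -[p,q]/2\\
p\,p'\,q & 1 & 1\\
q\,p\,p',\quad p\,q\,q',\quad q\,q'\,p,\quad q\,p & 0 & 0\\
p\,q\,p' & [p,q] & [p,q]-1/4\\
q\,p\,q' & 0 & -1/4\\
p\,q & 0 & [p,q]/2
\end{array}
\]
The second column minus the third is $\frac12$ for an even crossing, $\frac14$ for a covered ray, $-\frac12$ for a forbidden position between rays, and $0$ otherwise. Summing gives the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:order}]
If $m=\tm$, the proof of Lemma \ref{lem:count}(a) shows that there are no crossings and no covered rays.

Now suppose that $\pi=0$ in one word. We first show that this word has no crossings at all. Otherwise, among all blocks involved in a crossing, let $a$ be the one whose first letter is earliest. We may assume that $a$ is a particle block, as the other case is symmetric.

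Consider the holes between the letters of $a$. By the first paragraph, the diagram $m$ itself groups them into free blocks. Since $m\sim\tau$, their signs sum to zero. In $\tm$ none of these holes is a ray, because no ray is covered. Those which $\tm$ pairs with each other cancel. The rest belong to blocks crossing $a$, and by the choice of $a$ they are the first letters of those blocks. They form a nonempty set whose signs sum to zero, so one of them has the same sign as the first letter of $a$. This is an even crossing, contrary to $\pi=0$.

Number the sites in the order in which the word reads them. For a vertex $i$ on this side, let $m(i)$ be the other end of its arc in $m$, or $n+1$ if $i$ is a ray. Let $\epsilon_i=1$ if the particle at $i$ precedes the hole at $i$, and $\epsilon_i=-1$ otherwise.

Suppose the halves of $m$ and $\tm$ on this side differ, and let $i$ be the first vertex with $m(i)\ne\tm(i)$. Both values exceed $i$. If $\epsilon_i=1$ and $m(i)<\tm(i)$, then the particle block starting at $i$ crosses or covers the hole block starting at $i$. If $\epsilon_i=-1$ and $m(i)>\tm(i)$, the same happens with the roles exchanged. Both cases are excluded, so $\epsilon_im(i)>\epsilon_i\tm(i)$.

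It remains to define the order. List the numbers $\epsilon_im(i)$ for the left word and then for the right word, and let $\succ$ compare these lists lexicographically. A diagram is determined by its list, so $\succ$ is a total order with the required property.
\end{proof}

\section{Temperley-Lieb Immanants as Lower Bounds for Mixed Products}

We now identify the numbers $|X_m(\nu)|$, using the uniqueness in Proposition \ref{prop:RS} in the manner of \cite{LRSW}. Put $X_m(\nu)=\emptyset$ if $\nu$ does not fit in a $k\times l$ rectangle.

\begin{thm}\label{thm:imm}
For every diagram $m$, we have $\displaystyle\imm_m(M)=\sum_{|\nu|=N}|X_m(\nu)|\,s_\nu$.
\end{thm}

\begin{proof}
Call the right side $y_m$. Theorem \ref{thm:upper} and the case $\tau=\sigma$ of Theorem \ref{thm:lower} give
\begin{equation}\label{eq:system}
\Delta_\sigma=\sum_{m\sim\sigma}y_m
\end{equation}
for every coloring $\sigma$. For a non-crossing matching $w$ of all $2k$ points, put $y_w=y_m$ if $w$ extends a diagram $m$, and $y_w=0$ otherwise. We check that the $y_w$ solve the system of Proposition \ref{prop:RS} for $M$.

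If $(I,J)$ gives equal signs to the two copies of some repeated row or column, then one of the two minors vanishes, and no extension of a diagram is compatible with $(I,J)$. Both sides are zero. Any other $(I,J)$ defines a coloring, and its equation is \eqref{eq:system}. Uniqueness gives $y_w=\imm_w(M)$.
\end{proof}

Theorems \ref{thm:lower} and \ref{thm:imm} together give the first part of the main theorem.

\begin{thm}\label{thm:main}
For all colorings $\sigma,\tau$, we have $\displaystyle\Delta_{\sigma,\tau}\ge_s\sum_{m\sim\sigma,\ m\sim\tau}\imm_m(M)$.
\end{thm}

The second part is the conjecture of Bergeron, Biagioli and Rosas.

\begin{thm}\label{thm:BBR}
For all skew shapes $\lambda/\alpha$ and $\mu/\beta$, we have $s_{\lambda^*/\alpha^*}\,s_{\mu^*/\beta^*}\ge_s s_{\lambda/\alpha}\,s_{\mu/\beta}$.
\end{thm}

\begin{proof}
Write all four partitions with $r$ parts, and take $n\ge r+\max(\lambda_1,\mu_1)$. Let $A_\sigma,B_\sigma,A'_\sigma,B'_\sigma$ be the $r$-subsets of $[n]$ corresponding to $\lambda,\mu,\alpha,\beta$. They determine $d$, $d'$ and a coloring $\sigma$ with $\Delta_\sigma=s_{\lambda/\alpha}s_{\mu/\beta}$. By Lemma \ref{lem:star}, we have $\Delta_{\sigma,-\sigma}=s_{\lambda^*/\alpha^*}s_{\mu^*/\beta^*}$. The colorings $\sigma$ and $-\sigma$ have the same compatible diagrams, so Theorem \ref{thm:main} and \eqref{eq:system} give
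\[ \Delta_{\sigma,-\sigma}\ge_s\sum_{m\sim\sigma}\imm_m(M)=\Delta_\sigma.\qedhere \]
\end{proof}

The same argument allows us to recolor only some of the strands. Define the \textbf{level} of a left vertex $j$ to be $\sigma(j)/2$ plus the sum of the signs of the left vertices less than $j$. Define the levels of right vertices in the same way. For a set $S$ of half-integers, let $\sigma_S$ be obtained from $\sigma$ by reversing the signs of all vertices whose level lies in $S$. The partial sums of the signs run from $0$ to $|A_\sigma|-|B_\sigma|$ on both sides. So the signs at each level have the same total on both sides, and $\sigma_S$ is again a coloring.

\begin{cor}\label{cor:levels}
For every coloring $\sigma$ and all sets $S,T$ of half-integers, we have $\Delta_{\sigma_S,\sigma_T}\ge_s\Delta_\sigma$.
\end{cor}

\begin{proof}
Let $m\sim\sigma$. The signs under an arc of $m$ sum to zero. The signs preceding a through strand have the same sum on both sides. Hence each strand joins two vertices of the same level, so $m\sim\sigma_S$ and $m\sim\sigma_T$. Now apply Theorem \ref{thm:main}. The additional immanants in its sum are Schur positive by Theorem \ref{thm:imm}.
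\end{proof}

\begin{remark}
Suppose $|A_\sigma|=|B_\sigma|$. Taking both $S$ and $T$ to be the set of negative levels gives the cell transfer inequality of \cite{LPP}. Taking $S$ empty and $T$ to be the set of all levels gives Theorem \ref{thm:BBR}. The cases $S=T$ follow from \cite{RS,RS2} alone, while the cases $S\ne T$ use the second coloring.
\end{remark}

\end{document}
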